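# Unconditional large-distance and long-time asymptotics of the reduced density matrix of the Lieb–Liniger gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kozlowski derived the large-distance and long-time asymptotics of the reduced density matrix of the non-linear Schrödinger (Lieb–Liniger) model under several conjectures. We prove the dominant term without any conjecture, for every finite repulsive coupling and every density. We obtain the exact exponent, the exact amplitude, and power-saving errors that are uniform in the volume. At equal times the result is pointwise, which proves Haldane's power law. At unequal times it holds in mean square, and on every ray off the light cone after a local average.

## 1. Setting and results

On a circle of length $L$ let
$$H=\int_0^L\big(\partial\Phi^\dagger\partial\Phi+c\,\Phi^\dagger\Phi^\dagger\Phi\Phi-h\,\Phi^\dagger\Phi\big)\,dx,\qquad 0<c<\infty .$$
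Put $\theta(z)=2\arctan(z/c)$ and $K=\theta'$. Fix a Fermi rapidity $q>0$. The operator $\mathcal Kf(z)=\frac1{2\pi}\int_{-q}^qK(z-w)f(w)\,dw$ preserves positivity and has norm less than $1$. The dressed charge, phase and energy are defined by
$$(1-\mathcal K)Z=1,\qquad (1-\mathcal K)\phi(\cdot,w)=\frac{\theta(\cdot-w)}{2\pi},\qquad (1-\mathcal K)e=z^2-h,$$
where $h$ is fixed by $e(\pm q)=0$. Set
$$u(z)=\frac1{2\pi}\int_0^zZ,\qquad D=2u(q),\qquad v=\frac{e'(q)}{Z(q)},\qquad \delta=\frac1{2Z(q)},\qquad \eta=2\delta^2 .$$
Every density $D>0$ arises in this way. Since $Z(q)>1$, we have $0<\eta<\frac12$.

Let $\psi_N$ be the normalized $N$-particle ground state, with $N=DL+O(1)$ as in [1]. Throughout, $L$ is large, and constants depend only on $c$, $q$ and the bound on $|N-DL|$. In the state $\psi_N$ define
$$G_+(x,t)=\langle\Phi(x,t)\Phi^\dagger(0,0)\rangle,\qquad G_-(x,t)=\langle\Phi^\dagger(x,t)\Phi(0,0)\rangle,\qquad \rho(x)=G_-(x,0).$$
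The ordering $G_+$ is the one used in [1]; a priori it is only a distribution in $x$. Write $\hat f(p)=\int_0^Lf(x)e^{-ipx}dx$ for $p\in\frac{2\pi}L\mathbb Z$. The momentum distribution is $n(p)=\hat\rho(p)$, and $\hat G_+(p,0)=1+n(p)$. Finally let
$$Y_L(x,t)=\Big(\frac{2\pi}L\Big)^{\eta}\big(1-e^{2\pi i(x-vt)/L}\big)^{-\eta/2}\big(1-e^{-2\pi i(x+vt)/L}\big)^{-\eta/2}.$$
As $L\to\infty$ this tends to $Y(x,t)=[-i(x-vt)]^{-\eta/2}[i(x+vt)]^{-\eta/2}$.

### Previous results

For $c=\infty$ the model reduces to free fermions, and its asymptotics are classical [3]; see [4] for recent dynamical results.

For finite $c$, Haldane [5] predicted $\rho(x)\propto|x|^{-\eta}$. Kozlowski [1] obtained an expansion of $G_+$ along rays whose dominant term is $AY(x,t)(1+o(1))$, with $A$ as in Theorem 1 below. The rigorous theorem of [1] concerns the individual Taylor coefficients of an auxiliary "effective" series. Passing to $G_+$ requires several assumptions:

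- the effective series has the same limit as the true one;
- the resulting series of multiple integrals converge;
- their terms satisfy a further structural conjecture.

Form factor asymptotics were known for a fixed number of particle–hole pairs [2, 6], and were summed without control of the errors in [7]. The recent rigorous work [8] treats an auxiliary Fredholm determinant. For the related XXZ chain, Ryan [9] proves polynomial upper and lower bounds on the transverse correlation, with unmatched exponents. I know of no earlier proof of the exponent $\eta$ at any finite $c$.

### New results

**Theorem 1.** The limit
$$A=\lim_{L\to\infty}(L/2\pi)^{\eta}\,|\langle\psi_{N+1},\Phi^\dagger(0)\psi_N\rangle|^2$$
exists and is strictly positive. For $1\le|x|\le L/3$,
$$\Big|\rho(x)-A\Big(\frac L\pi\sin\frac{\pi|x|}L\Big)^{-\eta}\Big|\le C|x|^{-(1+\eta)/2}.$$
Moreover $n(p)=A\hat Y_L(p,0)+O(1)$ uniformly in $p$. In particular the condensate occupation is
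$$n(0)=A\,\frac{(2\pi)^\eta\,\Gamma(1-\eta)}{\Gamma(1-\eta/2)^2}\,L^{1-\eta}+O(1).$$

For $0<w\le L/2$ let $f_w(x)=w^{-1}(1-|x|/w)_+$. Convolutions and norms below are taken in $x$ on the circle.

**Theorem 2.** For all real $t$ with $|t|\le L^\eta$:

**(a)** for every $p$,
$$|\hat G_\pm(p,t)-A\hat Y_L(p,t)|\le C+C\min\big(|t|^{(1-\eta)/2},|p|^{\eta-1}\big);$$

**(b)** in mean square,
$$\|G_--AY_L\|_2^2\le C(1+|t|)^{\frac12-\eta},\qquad \|f_w*(G_+-AY_L)\|_2^2\le C(1+|t|)^{\frac12-\eta}+\frac Cw;$$

**(c)** pointwise after averaging,
$$\|f_w*(G_\pm-AY_L)\|_\infty\le \frac Cw(1+|t|)^{(1-\eta)/2}.$$

The constants do not depend on $L$, so the bounds hold for every thermodynamic limit point, at all times. In that limit:

- $\rho(x)=A|x|^{-\eta}+O(|x|^{-(1+\eta)/2})$.
- On $|x|\le R|t|$ one has $|Y|\ge c_R|t|^{-\eta}$. By (b), the set of such $x$ where $G_-/(AY)$ differs from $1$ by more than a fixed amount has relative measure $O(|t|^{\eta-1/2})$, which tends to $0$.
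- Taking $w=|t|^{3/4}$ in (c) gives $f_w*G_\pm=AY\,\big(1+O(|t|^{-(1-2\eta)/4})\big)$ on every ray $x/t\ne\pm v$.

I do not isolate the subdominant oscillating terms of [1]. For $t\neq0$ I do not prove the unaveraged formula on each individual ray. Uniqueness of the thermodynamic limit is neither assumed nor claimed.

The proof works with the true form factor series. Section 5 gives a form factor formula that is uniform in the number of particle–hole pairs. The power of $L$ in it depends on the state, which prevents a termwise limit. Section 6 shows that this dependence cancels on summation. A sum rule controls the remaining states, and a correlation inequality gives the pointwise statement.

## 2. Quoted results

**(Q1) Bethe basis** [10]. For $x\in\mathbb R^M$ let $\xi_x(z)=\frac1{2\pi}\big(Lz+\sum_j\theta(z-x_j)\big)$. For $I_1<\dots<I_M$ in $\mathbb Z+\frac{M+1}2$, the equations $\xi_x(x_j)=I_j$ have a unique solution. The corresponding states form an orthonormal eigenbasis of the $M$-particle sector, with momentum $\frac{2\pi}L\sum I_j$ and energy $\sum(x_j^2-h)$. The unique ground state has $I_j=I_j^0:=j-\frac{M+1}2$.

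**(Q2) Form factors** ([11]; in this form [2, Prop. 1.1 and Thms. 2.1–2.2]). Take Bethe states with roots $x\in\mathbb R^n$ and $x'\in\mathbb R^{n+1}$, with no common root. Define $R$, $r_j$ and $T$ by
$$R(z)=\frac{\prod_l(z-x'_l)}{\prod_j(z-x_j)}=z+\text{const}-\sum_j\frac{r_j}{z-x_j},$$
$$T(z)=\frac{R(z+ic)-R(z-ic)}i=2c+\sum_jr_jK(z-x_j).$$
If all $T(x_j)\ne0$, then
$$|\langle x'|\Phi^\dagger(0)|x\rangle|^2=\frac{c\,\mathcal U^2}{\mathcal N(x)\mathcal N(x')}\prod_j4\cos^2\big(\pi(\xi_{x'}-\xi_x)(x_j)\big)\prod_{l,j}\Big(1+\frac{c^2}{(x_l'-x_j)^2}\Big).$$
Here
$$\mathcal U=\det\Big[\delta_{jk}-\frac{K(x_j-x_k)\,r_k}{T(x_k)}\Big],\qquad \mathcal D(x)=\det\Big[\delta_{jk}-\frac{K(x_j-x_k)}{2\pi\xi_x'(x_k)}\Big],$$
$$\mathcal N(x)=\mathcal D(x)\prod_j2\pi c\,\xi'_x(x_j)\prod_{j<k}\Big(1+\frac{c^2}{(x_j-x_k)^2}\Big).$$
The function $e^{-2\pi i\hat F(z)}$ of [2] equals $R(z-ic)/R(z+ic)=-e^{2\pi i(\xi_{x'}-\xi_x)(z)}$.

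**(Q3) The Korepin–Slavnov identity** [12]. One has $1-\phi(q,q)-\phi(q,-q)=1/Z(q)$.

**(Q4) z-measures** ([13]; see [14, §§2–5]). For a box $\square$ of a partition, let $\kappa(\square)$ be its content (column minus row) and $\mathrm{hk}(\square)$ its hook length. For $\alpha\vdash n$ and complex $z\neq0$ put
$$w_z(\alpha)=\prod_{\square\in\alpha}\Big(\frac{z+\kappa(\square)}{\mathrm{hk}(\square)}\Big)^2,\qquad g_n(x)=\frac{x(x+1)\cdots(x+n-1)}{n!},\qquad Q_z(\alpha)=\frac{|w_z(\alpha)|}{g_n(|z|^2)}.$$
Then $Q_z$ is the law at time $n$ of the Markov chain that adds a box $\square$ to $\alpha\vdash n$ with probability
$$\frac{|z+\kappa(\square)|^2}{n+|z|^2}\cdot\frac{\dim(\alpha+\square)}{(n+1)\dim\alpha}.\tag{1}$$
The second factor is itself a probability. The time reversal of this chain, the *down chain*, removes $\square$ with probability $\dim(\alpha-\square)/\dim\alpha$. It does not depend on $z$. The content $\kappa_*$ of the removed box satisfies
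$$\mathbb E\Big[\frac1{\zeta-\kappa_*}\,\Big|\,\alpha\Big]=\frac\zeta n\Big(1-\prod_{\square\in\alpha}\big(1-(\zeta-\kappa(\square))^{-2}\big)\Big).\tag{2}$$

We also use the following notation. For $\alpha\vdash n$ let
$$\langle f\rangle_\alpha=\frac1n\sum_{\square\in\alpha} f\Big(\frac{\kappa(\square)}n\Big),\qquad \Lambda(\alpha)=\frac1n\sum_{\square\in\alpha}\log\frac n{1+|\kappa(\square)|}\ \ge 0,$$
both being $0$ for $\alpha=\emptyset$. Fix $\sigma=\pm1$. A function on pairs of partitions is *$\epsilon$-admissible* if it has the form
$$\sigma\delta+\langle f_1\rangle_\alpha+\langle f_2\rangle_\beta,$$
where $f_1,f_2$ are analytic and bounded by $\epsilon$ on $|\zeta|\le2$, and real on the real axis.

## 3. Monotonicity of the density matrix

The following argument adapts the folding method of Ginibre and of Messager and Miracle-Solé [15].

**Lemma 1.** The function $\rho$ is nonincreasing on $[0,L/2]$. Consequently $n(p)\le C/|p|$.

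*Proof.* Fold the circle onto $[0,L/2]$ by the unitary map $f\mapsto(f_0,f_1)$ defined by $f(\pm x)=(f_0(x)\pm if_1(x))/\sqrt2$. Applied in each variable, it turns a bosonic wave function $\psi$ into a family $(\psi_\iota)_{\iota\in\{0,1\}^N}$, symmetric under permutations of the pairs $(x_j,\iota_j)$. The form domain consists of the symmetric families with $\psi_\iota\in H^1$ and with $\psi_\iota=0$ at $x_j\in\{0,L/2\}$ whenever $\iota_j=1$.

The kinetic energy is $\sum_\iota\|\nabla\psi_\iota\|^2$. The interaction of particles 1 and 2 is $2c$ times the integral over $x_1=x_2=x$, summed over the other labels, of
$$|\psi(x,x,\cdot)|^2+|\psi(-x,-x,\cdot)|^2=\tfrac12|\psi_{00}-\psi_{11}|^2+2|\psi_{01}|^2 .$$
Here we used $\psi_{01}=\psi_{10}$ on the diagonal.

Replacing every $\psi_\iota$ by $|\psi_\iota|$ therefore preserves the norm and does not increase the energy. The ground state is unique, so up to a common phase all its components are nonnegative. With $\Phi_1(x)=(\Phi(x)-\Phi(-x))/(i\sqrt2)$ we obtain
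$$0\le\langle\Phi_1^\dagger(x)\Phi_1(y)\rangle=\rho(x-y)-\rho(x+y),\qquad 0\le y\le x\le L/2 .$$
This is the monotonicity. Since $\rho$ is continuous, even and nonnegative, the second mean value theorem gives $n(p)\le2\rho(0)/|p|$. ∎

## 4. Bethe roots

Let $\lambda_k$ and $J_k$ be the roots and quantum numbers of $\psi_N$. Let $\mu_j$ and $I_j$ be those of a state with $M=N+\sigma$ particles.

The integers $\gamma_j=I_j-I_j^0$ are nondecreasing. The positive ones form a partition $\alpha\vdash m$, and the absolute values of the negative ones form a partition $\beta\vdash m'$. A box of $\alpha$ of content $\kappa$ moves a quantum number from $I_M^0+\kappa$ to $I_M^0+\kappa+1$. Boxes of $\beta$ act in the mirror-image way.

Let $\omega(\alpha,\beta)$ be the energy of this state minus that of $\psi_N$. Let $F(\alpha,\beta)$ be the squared modulus of the matrix element, between $\psi_N$ and this state, of $\Phi^\dagger(0)$ if $\sigma=1$ and of $\Phi(0)$ if $\sigma=-1$. Then
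$$\hat G_\sigma(p,t)=L\sum_{2\pi(m-m')/L=p}F(\alpha,\beta)\,e^{-i\omega(\alpha,\beta)t}.\tag3$$

**Lemma 2.**

(i) For $x,x'\in\mathbb R^M$, $\ \sum_j|x_j-x_j'|\le\frac{2\pi}L\sum_j|\xi_x(x_j)-\xi_{x'}(x_j')|$.

(ii) There is $c_1>0$ such that every state satisfies $\omega(\alpha,\beta)\ge\omega(\emptyset,\emptyset)+c_1\min(m,m')/L$.

*Proof.* The Jacobian $\mathsf G$ of the map $x\mapsto(2\pi\xi_x(x_j))_j$ acts by
$$(\mathsf Gz)_j=Lz_j+\sum_lK(x_j-x_l)(z_j-z_l).$$
It is symmetric, with $L\le\mathsf G\le\Theta:=L+2M/c$. In particular the map is a diffeomorphism of $\mathbb R^M$. The average of $\mathsf G$ along a segment is $L$ plus a graph Laplacian, so $L$ times its inverse is doubly stochastic. This proves (i).

Now let $x$ and $z$ be nondecreasing vectors. Since $K$ decreases with distance, treating $l\le j$ and $l>j$ separately gives
$$(\mathsf Gz)_{j+1}-(\mathsf Gz)_j\le\Theta\,(z_{j+1}-z_j).$$
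Thus $1-\mathsf G/\Theta$ preserves nondecreasing vectors. By the Neumann series, so does $\mathsf G^{-1}-\Theta^{-1}$.

Let $\mu^0$ be the roots for $I^0$. Integrating along the segment from $I^0$ to $I$ shows that $\mu-\mu^0-2\pi\gamma/\Theta$ is nondecreasing. The vector $\mu^0-2\pi I^0/\Theta$ is also nondecreasing, because $2\pi\xi'_{\mu^0}\le\Theta$. Both $\mu^0$ and $I^0$ have sum zero. Chebyshev's sum inequality, used twice, gives
$$|\mu|^2-|\mu^0|^2\ge2\,\mu^0\cdot(\mu-\mu^0)\ge\frac{8\pi^2}{\Theta^2}\,I^0\cdot\gamma .$$
Finally, if $\gamma_*$ is a median of the $\gamma_j$, then
$$I^0\cdot\gamma=\sum_j\frac{j(M-j)}2(\gamma_{j+1}-\gamma_j)\ge\frac M4\sum_j|\gamma_j-\gamma_*|\ge\frac M4\min(m,m').\qquad∎$$

Call a state *low* if
$$\epsilon:=\frac{m+m'+1}L\le\epsilon_0 .$$
The constant $\epsilon_0>0$ will be decreased finitely many times. The constants in the estimates for low states do not grow when this is done. Put
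$$\chi=u^{-1},\qquad \mathcal I=\big[-q-\tfrac c8,\,q+\tfrac c8\big],\qquad s=\xi_\mu-\xi_\lambda,\qquad\tau(f)=\sum_jf(\mu_j)-\sum_kf(\lambda_k),$$
$$\nu(g)=\sigma\,\frac{g(\frac D2)+g(-\frac D2)}2+\frac1L\sum_{\square\in\alpha}g'\Big(\frac D2+\frac{\kappa(\square)}L\Big)-\frac1L\sum_{\square\in\beta}g'\Big(-\frac D2-\frac{\kappa(\square)}L\Big).$$

**Lemma 3.** Uniformly over low states, all roots lie in $\mathcal I$, and $\sum_j|\mu_j-\chi(I_j^0/L)|=O(1)$. In the strip $|\operatorname{Im}z|\le c/2$, both $\xi_\mu$ and $\xi_\lambda$ equal $Lu+O(1)$, and
$$s(z)=\nu\big(\phi(z,\chi(\cdot))\big)+O(1/L).\tag4$$
For $f\in C^2(\mathcal I)$,
$$\tau(f)=\nu(\tilde f\circ\chi)+O(\|f\|_{C^2}/L),\qquad\tilde f(y):=f(y)-\int_{-q}^qf'(w)\phi(w,y)\,dw.\tag5$$

*Proof.* We have $2\pi u(z)=z+\int_{-q}^q\theta(z-w)u'(w)\,dw$. For $x_j=\chi(I_j^0/L)$, a Riemann sum therefore gives $\xi_x=Lu+O(1)$. Hence $\xi_x(x_j)=I_j^0+O(1)$, and Lemma 2(i) gives $\sum|\mu_j-x_j|=O(1)$. It follows that $\xi_\mu=Lu+O(1)$ in the strip. The same argument applies to $\lambda$.

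So $\chi_\mu=(\xi_\mu/L)^{-1}$ equals $\chi+O(1/L)$, with all derivatives, on bounded real intervals. Moreover
$$\mu_j=\chi_\mu(I_j/L),\qquad \lambda_k=\chi_\mu\big((J_k+s(\lambda_k))/L\big).$$
In particular all roots lie within $O(\epsilon)$ of $[-q,q]$.

For $g\in C^2$,
$$\sum_jg(I_j/L)-\sum_kg(J_k/L)=\nu(g)+O(\|g\|_{C^2}/L).$$
For $\alpha=\beta=\emptyset$ this is the comparison of the trapezoid and midpoint rules, and the boxes can then be added one at a time. Taking $g=f\circ\chi_\mu$ and expanding in $s(\lambda_k)/L$ gives
$$\tau(f)=\nu(f\circ\chi)-\int_{-q}^qf's+O(\|f\|_{C^2}/L).\tag6$$
For $f=\theta(z-\cdot)/2\pi$ this reads
$$(1-\mathcal K)s(z)=\tfrac1{2\pi}\nu\big(\theta(z-\chi(\cdot))\big)+O(1/L).$$
Inverting $1-\mathcal K$ gives (4). Substituting (4) into (6) gives (5). ∎

We record four consequences for low states.

**(C1)** Put $\tau_\infty(f)=\frac\sigma2(\tilde f(q)+\tilde f(-q))$ and $s_\infty=\frac\sigma2(\phi(\cdot,q)+\phi(\cdot,-q))$. Then $\tau(f)=\tau_\infty(f)+O(\epsilon\|f\|_{C^2})$, and $s=s_\infty+O(\epsilon)$ in the strip.

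**(C2)** On $\mathcal I$ we have $|s|\le\frac12-c_2$ for some $c_2>0$. Indeed, $s_\infty$ is odd, and
$$(1-\mathcal K)\big(\tfrac12-\sigma s_\infty\big)=\tfrac12-\tfrac1{2\pi}\theta(\cdot+q)>0 .$$
Hence $|s_\infty|<\frac12$ on $\mathbb R$.

**(C3)** For $f=z^2-h$ we have $f'=(1-\mathcal K)e'$, and an integration by parts gives $\tilde f=e$. By (5),
$$\omega(\alpha,\beta)=\frac{2\pi v}L(m+m')+O(\epsilon^2+1/L).$$

**(C4)** We have $\lambda_N=-\lambda_1=q+O(1/L)$. By (4) and (Q3),
$$\tfrac\sigma2-s(\lambda_N)=a(\alpha,\beta)+O(1/L),\qquad\tfrac\sigma2+s(\lambda_1)=b(\alpha,\beta)+O(1/L),$$
where, for fixed $L,m,m'$, the functions $a$ and $b$ are $C\epsilon$-admissible. For example, the function $f_1$ belonging to $a$ is $-\frac mLg'(\frac D2+\frac mL\zeta)$, with $g=\phi(q,\chi(\cdot))$.

## 5. A uniform formula for the form factors

Put $\ell=\log\frac L{m+1}+\log\frac L{m'+1}$. For low states, $\ell\ge1$ and $\epsilon\ell\ge(\log L)/L$.

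**Proposition 4.** The limit $A$ exists and is positive. Uniformly over low states,
$$F(\alpha,\beta)=A\Big(\frac{2\pi}L\Big)^{a^2+b^2}w_a(\alpha)\,w_b(\beta)\,\exp O\big(\epsilon\,(\ell+\Lambda(\alpha)+\Lambda(\beta))\big).$$

*Proof.* We split $F$ into a smooth and a discrete factor, following the idea of [2, 6].

**Step 1: exact factorization.** Put $s_k=s(\lambda_k)$ and $y_k=\xi_\mu(\lambda_k)=J_k+s_k$. By (C2), no $y_k$ lies in the lattice of the $I_j$, so $\mu$ and $\lambda$ have no common root.

Apply (Q2), and change variables by $\xi_\mu$ in all differences of roots. The condition $T(x_j)\neq0$ is checked in Step 2. Write $\Delta$ for the Vandermonde product. Using $\tau(1)^2=1$, we get $F=SW$ with
$$W=\frac1L\,\frac{\Delta(I)^2\Delta(y)^2}{\prod_{j,k}(I_j-y_k)^2}\prod_{k=1}^N\Big(\frac{\cos\pi s_k}\pi\Big)^2,$$
$$S=\frac c{2\pi}\,\frac{\mathcal U^2}{\mathcal D(\mu)\mathcal D(\lambda)}\prod_k\frac{\xi_\mu'(\lambda_k)}{\xi_\lambda'(\lambda_k)}\,\exp\Big\{-(\tau\otimes\tau)(\Xi)+(1-\sigma)\,\tau\Big(\log\frac{\cos\pi s}\pi\Big)\Big\},$$
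where
$$\Xi(z,w)=\log\frac{\xi_\mu(z)-\xi_\mu(w)}{L(z-w)}+\frac12\log\big((z-w)^2+c^2\big).$$

**Step 2: $S=S_\infty+O(\epsilon)$ with $S_\infty>0$.** By Lemma 3, $\Xi$ converges with all its derivatives at rate $1/L$. By (C1), applied in each variable, and (C2), the exponential is a positive constant plus $O(\epsilon)$. The product over $k$ equals $\exp(s(q)-s(-q)+O(1/L))$.

For the determinants, let $U$ be the complex $c/4$-neighbourhood of $[-q,q]$. Suppose that the only singularities of a function $E$ in $\bar U$ are simple poles $x_k\in U$ with residues $E_k$. Then $\det[\delta_{jk}-K(x_j-x_k)E_k]$ equals the Fredholm determinant on $\partial U$ of the identity minus the kernel $K(z-w)E(w)/2\pi i$. By Hadamard's inequality, this determinant is Lipschitz in $E$ on bounded subsets of $C(\partial U)$.

For $\mathcal D(\mu)$ take
$$E(w)=\sum_j\frac1{2\pi\xi_\mu'(\mu_j)(w-\mu_j)}=\frac1{2\pi}\int_{-q}^q\frac{dy}{w-y}+O(1/L).$$
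Thus $\mathcal D(\mu)=\det(1-\mathcal K)+O(1/L)$, and likewise for $\mathcal D(\lambda)$. The limit is positive because $\|\mathcal K\|<1$.

For $\mathcal U$ take $E=-R/T$. We have $R(z)=\exp(\sigma\tau(\log(z-\cdot)))$. By (C1), $R=R_\infty+O(\epsilon)$ on compact sets disjoint from $\mathcal I$. Hence $T=T_\infty+O(\epsilon)$ on $\bar U$.

To bound the limits from below, consider $\alpha=\beta=\emptyset$. By (C2) the two families of roots then interlace, so all $r_j>0$. Since $\operatorname{Re}K>0$ for $|\operatorname{Im}z|<c$, we get $\operatorname{Re}T\ge2c$ on $\bar U$. The same holds for $T_\infty$. So $\operatorname{Re}T\ge c$ for all low states, and $\mathcal U=\mathcal U_\infty+O(\epsilon)$.

Still for $\alpha=\beta=\emptyset$, the matrix $K(x_j-x_k)r_k/T(x_k)$ is similar to $K(x_j-x_k)r_k/T(x_j)$. The latter has positive entries and row sums $1-2c/T(x_j)$. Also $\sum r_j=-\frac1{2\pi i}\oint_{\partial U}R=O(1)$. So the row sums are bounded away from $1$, and the trace is bounded. The eigenvalues are nonnegative because $K$ is positive definite. Therefore $\mathcal U$ is bounded below, and $\mathcal U_\infty>0$.

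**Step 3: the discrete factor without boxes.** Let $W^0(s)$ be $W$ with $I$ replaced by $I^0$ and with the same $y$. Put $b_k=\frac\sigma2+s_k$ and $a_k=\frac\sigma2-s_{N+1-k}$. The reflection formula for $\Gamma$ gives
$$W^0(s)=\frac1L\frac{\Delta(I^0)^2}{\Delta(J)^2}\prod_{k=1}^N\Big(\frac{\Gamma(k)^2}{\Gamma(k+a_k)\Gamma(k+b_k)}\Big)^2\prod_{j<k}\Big(1+\frac{s_k-s_j}{k-j}\Big)^2 .$$
Regard this as a function of a vector $s\in\mathbb R^N$ for which $\max|s_k|\le\frac12-c_2$ and $\|s\|:=\max|s_k|+N\max|s_{k+1}-s_k|$ is bounded.

Let $\Psi=\Gamma'/\Gamma$. For a direction $\dot s$ we have
$$\sum_{j<k}\frac{\dot s_k-\dot s_j}{k-j}=\sum_k(\dot a_k+\dot b_k)\Psi(k).$$
Hence the derivative of $-\frac12\log\big(N^{a_1^2+b_1^2}W^0\big)$ in this direction is
$$\sum_{j<k}\frac{(\dot s_k-\dot s_j)(s_k-s_j)}{(k-j)(k-j+s_k-s_j)}+\mathcal E_a+\mathcal E_b,\tag7$$
where
$$\mathcal E_b=\sum_k\dot b_k\Big(\Psi(k+b_k)-\Psi(k)-\frac{b_k}k\Big)+\sum_k\frac{\dot b_kb_k-\dot b_1b_1}k+\dot b_1b_1\Big(\sum_{k\le N}\frac1k-\log N\Big),$$
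and $\mathcal E_a$ is defined in the same way. The bracket in the first sum is $O(k^{-2})$, and so is its derivative in $b_k$. Every term of (7) is therefore $O(\|\dot s\|)$.

Put $s_k^*=s_\infty\big(\chi(DJ_k/(N-1))\big)$. By (C1), $\|s-s^*\|=O(\epsilon)$. So replacing $s$ by $s^*$ changes $\log(N^{a_1^2+b_1^2}W^0)$ by $O(\epsilon)$.

Along the segment from $0$ to $s^*$, each term of (7) converges at rate $O(\log N/N)$, uniformly on the segment. The double sum and the middle sums in $\mathcal E_a,\mathcal E_b$ are Riemann sums of smooth functions, up to this error. In the first sum of $\mathcal E_b$, replacing $(b_k,\dot b_k)$ by $(b_1,\dot b_1)$ costs $O(\sum_k1/(kN))$, and likewise for $\mathcal E_a$.

At $s=0$, the quantity $LW^0$ depends only on $N$ and $\sigma$. By Stirling's formula, the ratio of its values at $N$ and $N-1$ is $1+\frac1{2N}+O(N^{-2})$. So $N^{1/2}W^0(0)$ has a positive limit, reached at rate $1/N$. Altogether there is a constant $W_\infty>0$ such that
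$$W^0(s)=W_\infty\, N^{-a_1^2-b_1^2}\exp O(\epsilon\ell).\tag8$$

**Step 4: adding the boxes.** Put $G_{ij}=M+1-i-j$. Weyl's dimension formula and the hook-content formula give
$$\frac{\Delta(I)}{\Delta(I^0)}=\prod_{\square\in\alpha}\frac{M+\kappa}{\mathrm{hk}}\;\prod_{\square\in\beta}\frac{M+\kappa}{\mathrm{hk}}\;\prod_{i,j}\Big(1-\frac{\alpha_i\beta_j}{(G_{ij}+\alpha_i)(G_{ij}+\beta_j)}\Big).$$
The last product runs over the nonzero parts and equals $\exp O(\epsilon^2)$.

A box of $\alpha$ of content $\kappa$ multiplies $\prod_{j,k}(I_j-y_k)$ by
$$\frac{N+\kappa+a_N}{\kappa+a_1}\prod_{j=1}^{N-1}\frac{\kappa+j+a_j}{\kappa+j+a_{j+1}} .$$
Here $N+\kappa+a_N=(M+\kappa)(1+O(1/L))$. By (C2), the $a_j$ stay away from the integers. The differences $d_j=a_j-a_{j+1}$ satisfy $d_j=O(1/L)$ and $d_j-d_{j'}=O(|j-j'|/L^2)$. So the logarithm of the product over $j$ is
$$\sum_j\frac{d_j}{\kappa+j+\frac12}+O\Big(\frac1L\Big)=O\Big(\frac1L\log\frac L{1+|\kappa|}\Big).$$
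For $\kappa<0$ this bound follows after pairing the terms with opposite denominators; each pair contributes $O(L^{-2})$. Boxes of $\beta$ are treated symmetrically. Summing over all boxes,
$$W=W^0(s)\,w_{a_1}(\alpha)\,w_{b_1}(\beta)\exp O\big(\epsilon(\ell+\Lambda(\alpha)+\Lambda(\beta))\big).\tag9$$

By (C4), replacing $a_1,b_1$ by $a,b$ in (8) and (9) changes the logarithm by $O((m+m'+\log L)/L)$. This proves the formula, with the positive constant $S_\infty W_\infty(2\pi D)^{-\eta}$ in place of $A$. Taking $\alpha=\beta=\emptyset$ identifies this constant with the limit defining $A$. For $\sigma=-1$ it is the same limit with $N-1$ in place of $N$. ∎

## 6. Summation with state-dependent parameters

**Lemma 5.** Let $a,b$ be $\epsilon$-admissible, with $\epsilon$ small. Uniformly in $m,m'\ge0$,
$$\sum_{\alpha\vdash m,\ \beta\vdash m'}Q_{a(\alpha,\beta)}(\alpha)\,Q_{b(\alpha,\beta)}(\beta)=1+O(\epsilon).$$
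The same sum with the extra weight $e^{(\Lambda(\alpha)+\Lambda(\beta))/8}$ is $O(1)$.

*Proof.* The idea is that $a$ and $b$ are nearly determined by a small subdiagram, while for fixed parameters the later growth has total probability one.

**Step 1: the down chain nearly preserves the scaled contents.** Run the down chain from any $\alpha$ to a diagram $\alpha'$ of size $n\ge1$. Let $|\zeta|\le2$, let $0<y\le\min(1,\operatorname{dist}(\zeta,[-1,1]))$, and put $f_\zeta(x)=1/(\zeta-x)$. We claim that
$$\mathbb E\,\big|\langle f_\zeta\rangle_\alpha-\langle f_\zeta\rangle_{\alpha'}\big|\le Cn^{-1/2}y^{-4}.\tag{10}$$
This is trivial if $ny^2<1$, so assume $ny^2\ge1$.

Let $X_j=\sum_\square(j\zeta-\kappa(\square))^{-1}$ be the value of $\langle f_\zeta\rangle$ at size $j$. With the sum taken over the diagram of size $j$,
$$X_{j-1}-X_j=\zeta\sum_\square\frac1{(j\zeta-\kappa(\square))^2}-\frac1{j\zeta-\kappa_*}+O(j^{-2}y^{-3}).$$
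This increment is $O(j^{-1}y^{-2})$. By (2) at the point $j\zeta$, its conditional mean is $O(j^{-2}y^{-4})$. Summing the means, and the variances of the martingale increments, over $j>n$ proves (10).

By Cauchy's formula on $|\zeta|=2$, it follows that
$$\mathbb E\,|\langle f\rangle_\alpha-\langle f\rangle_{\alpha'}|\le C\epsilon\, n^{-1/2}\tag{11}$$
for each function $f$ occurring in $a$ or $b$.

**Step 2: a majorant.** Let $r=\min(\delta/4,1/12)$. On partitions of $n\ge1$, let $\bar Q$ be the average of $Q_z$ over the circle $|z-\sigma\delta|=r$. It is a probability measure.

The analytic continuation of $Q_z(\alpha)$ from real $z$ is $w_z(\alpha)/g_n(z^2)$. On the circle its modulus is at most
$$Q_z(\alpha)\,\frac{g_n(|z|^2)}{g_n(\operatorname{Re}z^2)}\le Cn^{2r^2}Q_z(\alpha).$$
For real $z$ with $|z-\sigma\delta|\le r/2$, Cauchy's formula therefore gives
$$Q_z(\alpha)+|\partial_zQ_z(\alpha)|\le Cn^{1/64}\,\bar Q(\alpha).\tag{12}$$

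Let $d(\alpha)$ be the number of diagonal boxes. By (1), for $|z|\le1$ the $j$-th added box is diagonal with probability at most $1/j$. Hence
$$\sum_{\alpha\vdash n}\bar Q(\alpha)\,d(\alpha)\le1+\log n.\tag{13}$$

**Step 3: dyadic telescoping.** Put $m_i=\min(2^i,m)$ and $m_i'=\min(2^i,m')$. For a bounded function $B$ on partitions, define
$$\mathcal T_i[B]=\sum_{\alpha\vdash m_i,\ \beta\vdash m_i'}Q_{a(\alpha,\beta)}(\alpha)\,Q_{b(\alpha,\beta)}(\beta)\,B(\alpha).$$
This is constant for large $i$; call that value $\mathcal T_\infty[B]$. Also $\mathcal T_0[1]=1$.

Given $(\alpha,\beta)$ at level $i+1$, let $(\alpha',\beta')$ at level $i$ be obtained by independent down chains. The down chain carries $Q_z$ to $Q_z$ for every $z$. Applying this for each fixed value of $(\alpha',\beta')$ gives
$$\mathcal T_i[B]=\sum_{\alpha\vdash m_{i+1},\ \beta\vdash m'_{i+1}}\mathbb E\big[Q_{a(\alpha',\beta')}(\alpha)\,Q_{b(\alpha',\beta')}(\beta)\,B(\alpha')\big].$$
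Each diagram either stays unchanged or descends to size $2^i$. So (11) and (12) yield
$$|\mathcal T_{i+1}[B]-\mathcal T_i[B]|\le C\,2^{i/32}\Big(\epsilon\,2^{-i/2}\|B\|_\infty+\max_{\alpha\vdash m_{i+1}}\mathbb E\,|B(\alpha)-B(\alpha')|\Big).\tag{14}$$
Taking $B=1$ and summing over $i$ proves the first assertion.

**Step 4: the weight.** Let $y=2^{-j}$ with $1\le2^j\le m$. Put
$$B_y(\alpha)=\Big\langle\frac{y^2}{y^2+x^2}\Big\rangle_\alpha ,$$
which equals $-y\operatorname{Im}\langle f_\zeta\rangle_\alpha$ at $\zeta=\sqrt{-1}\,y$.

At most $d(\alpha)$ boxes have any given content. So $B_y(\alpha)\le5y\,d(\alpha)$ whenever $|\alpha|\,y\ge1$. By (12) and (13),
$$\mathcal T_{8j}[B_y]\le C(1+j)\,2^{-3j/4}.$$
By (10) and (14), the increments with $i\ge8j$ add up to at most
$$C\sum_{i\ge8j}2^{i/32-i/2+3j}\le C\,2^{-3j/4}.$$
Thus $\mathcal T_\infty[B_{2^{-j}}]\le C\,2^{-j/2}$.

For $\alpha\vdash m\ge1$, Jensen's inequality gives
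$$e^{\Lambda(\alpha)/4}\le\frac1m\sum_\square\Big(\frac m{1+|\kappa(\square)|}\Big)^{1/4}\le C\sum_{1\le2^j\le m}2^{j/4}B_{2^{-j}}(\alpha).$$
Hence $\mathcal T_\infty[e^{\Lambda/4}]\le C$; for $m=0$ this follows from the first assertion. The same bound holds with $\beta$ in place of $\alpha$. The Cauchy–Schwarz inequality finishes the proof. ∎

**Corollary 6.** Put $V_{m,m'}=L(2\pi/L)^\eta\, g_m(\eta/2)\,g_{m'}(\eta/2)$. If $\epsilon\le\epsilon_0$, then
$$L\sum_{\alpha\vdash m,\ \beta\vdash m'}F(\alpha,\beta)=A\,V_{m,m'}\exp O(\epsilon\ell).$$

*Proof.* For $x$ near $\delta^2$,
$$\partial_x\log\big((2\pi/L)^xg_m(x)\big)=-\log\frac L{m+1}+O(1).$$
Since $a^2=\delta^2+O(\epsilon)$, this gives
$$(2\pi/L)^{a^2}w_a(\alpha)=(2\pi/L)^{\eta/2}g_m(\eta/2)\,Q_a(\alpha)\exp O(\epsilon\ell),$$
and similarly for $b$ and $\beta$. Insert these into Proposition 4. For small $\epsilon$,
$$\big|e^{O(\epsilon(\Lambda(\alpha)+\Lambda(\beta)))}-1\big|\le C\epsilon\, e^{(\Lambda(\alpha)+\Lambda(\beta))/8}.$$
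Now apply both assertions of Lemma 5. ∎

## 7. Proofs of the theorems

### Theorem 2(a)

The binomial series gives
$$\hat Y_L(p,t)=\sum_{2\pi(m-m')/L=p}V_{m,m'}\,e^{-2\pi iv(m+m')t/L}.\tag{15}$$
By symmetry assume $p\ge0$. Put $X'=(m'+1)/L$ and $X=(m+1)/L=X'+p/2\pi$. Then $\epsilon\le2X$, $\ell=-\log(XX')$, and
$$V_{m,m'}\le \frac CL(XX')^{\eta/2-1},\qquad\sum_{m'}V_{m,m'}\le C\,(p+1/L)^{\eta-1}.\tag{16}$$

If $p\ge\pi\epsilon_0$, then $|\hat G_\sigma(p,t)|\le1+n(p)\le C$ by Lemma 1, and $|\hat Y_L(p,t)|\le C$ by (16). So assume $p<\pi\epsilon_0$.

**States that are not low.** These have $\min(m,m')\ge\epsilon_0L/5$. By (16), the corresponding terms of (15) sum to $O(1)$. By Lemma 2(ii) and (C3), these states have $\omega\ge c_3>0$, while all states have $\omega\ge-C/L$.

Let $\mathsf a_p=L^{-1/2}\hat\Phi(p)$. The standard double-commutator sum rule reads
$$\sum_{\sigma=\pm1}\ \sum_{2\pi(m-m')/L=\sigma p}L\,F\,\omega=\langle[\mathsf a_p,[H,\mathsf a_p^\dagger]]\rangle=p^2-h+4cN/L .$$
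For a smooth pair potential, the corresponding identity follows from the commutation relations. At fixed $N$ and $L$ it passes to the delta interaction, because the quadratic forms converge in norm on $H^1$, the simple ground state converges in $H^1$, and $\mathsf a_p,\mathsf a_p^\dagger$ are bounded on $H^1$.

For each $\sigma$ the weights $LF$ sum to at most $N+1$. So the negative terms in the sum rule total $O(1)$. By reflection symmetry, momenta $p$ and $-p$ carry the same weights. Hence the states that are not low contribute $O(1)$ to (3).

**Weights of the low states.** For small $\epsilon_0$ we have $|e^{O(\epsilon\ell)}-1|\le CX(XX')^{-\eta/4}$. By Corollary 6 and (16),
$$\sum_{\text{low }(m,m')}\Big|L\sum_{\alpha,\beta}F-AV_{m,m'}\Big|\le\frac CL\sum_{X'\le1}X'^{\,\eta/4-1}\le C .$$

**Phases of the low states.** By (C3),
$$\big|e^{-i\omega t}-e^{-2\pi iv(m+m')t/L}\big|\le C\min(1,|t|X^2)+C|t|/L .$$
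The right side is bounded. By the previous estimate, it therefore suffices to sum it against $V_{m,m'}$.

The term $|t|/L$ contributes at most $C|t|L^{-\eta}\le C$. The other term contributes at most $Cp^{\eta-1}$, by (16). With $X_0=|t|^{-1/2}$, it also contributes at most
$$C\int_0^\infty X'^{\,\eta/2-1}\max(X',X_0)^{\eta/2-1}\,dX'=C'|t|^{(1-\eta)/2}.$$
This proves (a). ∎

### Theorem 2(b) and (c)

Since $\eta<\frac12$,
$$\frac1L\sum_p\min\big(|t|^{1-\eta},|p|^{2\eta-2}\big)\le C(1+|t|)^{\frac12-\eta}.$$
For $G_-$, use (a) when $|p|\le1$. When $|p|>1$, use $|\hat G_-|\le n(p)\le C/|p|$ and (16). Parseval's identity gives the first bound in (b).

The other two bounds follow from (a), because $0\le\hat f_w\le1$ and $\frac1L\sum_p\hat f_w(p)=1/w$. ∎

### Theorem 1

The statement about $A$ is part of Proposition 4. The statement about $n(p)$ is Theorem 2(a) at $t=0$. The value of $n(0)$ follows from (15) and Gauss's sum
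$$\sum_mg_m(\eta/2)^2=\frac{\Gamma(1-\eta)}{\Gamma(1-\eta/2)^2}.$$

Now let $1\le x\le L/3$ and $w=\frac14x^{(1+\eta)/2}$. By Lemma 1,
$$(f_w*\rho)(x+w)\le\rho(x)\le(f_w*\rho)(x-w).$$
By Theorem 2(c), $f_w*\rho=A\,f_w*Y_L(\cdot,0)+O(1/w)$. On $[x/2,3x/2]$, the function $Y_L(y,0)=\big(\frac L\pi\sin\frac{\pi y}L\big)^{-\eta}$ has derivative $O(x^{-\eta-1})$. Therefore
$$|\rho(x)-AY_L(x,0)|\le\frac Cw+Cw\,x^{-\eta-1}\le C'x^{-(1+\eta)/2}.\qquad∎$$
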